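# The Global Optimization Geometry of Matrix Sensing Below the Convex Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the recovery of an $n\times n$ matrix $X^\star$ of rank $r=o(n)$ from $m$ Gaussian measurements by optimizing over two $n\times r$ factors. Nuclear norm minimization needs $(6+o(1))nr$ measurements for this task. We show that the factorization approach has a benign global landscape with two thirds as many. The objective is the norm of the residual plus a weight decay term with weight $\gamma$. For each fixed value of $\gamma^2/n$ in $[2,4)$, its landscape has a sharp phase transition at $m=r(2n+\gamma^2)$. Above this value there are no spurious local minima, a robust strict saddle property holds, and local search recovers $X^\star$ in polynomial time from any starting point. Below it, no factorization of $X^\star$ is a local minimum. In particular, $(4+\epsilon)nr$ measurements suffice, and this number does not depend on the singular values of $X^\star$. The proof compares the density of critical points of the sensing problem with that of a noisy matrix factorization problem.

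## I. Introduction

Quantum tomography, system identification and many tasks in machine learning require estimating a low-rank matrix from few linear measurements [2]. In the standard model we observe
$$y=\mathcal A(X^\star)\in\mathbb R^m,\qquad \mathcal A(X)_i=\langle A_i,X\rangle,$$
where $X^\star\in\mathbb R^{n\times n}$ has rank $r$ and the $A_i$ have independent $N(0,1)$ entries.

The convex approach minimizes the nuclear norm subject to $\mathcal A(X)=y$. For $r=o(n)$, it succeeds above $6nr$ measurements and fails below [3]–[5]. This is three times the number of degrees of freedom.

The factorization approach [6] writes $X=UV^{\mathrm T}$ and runs local search on the factors. Zhu, Li, Tang and Wakin [1] described its landscape on the whole space, using on the order of $nr^2\kappa^3$ Gaussian measurements, where $\kappa$ is the condition number of $X^\star$. They pointed out the gap to the information-theoretic order $nr$, which other analyses attain with large constants [7]–[9].

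These results justify factorization as a cheaper way to solve instances that the convex program already solves. They leave two questions open. Where exactly does a factored landscape become benign? Can it be benign when the convex program fails?

### A. Summary of results and outline

We answer both questions for the objective
$$G(U,V)=\|\mathcal A(UV^{\mathrm T})-y\|+\frac\gamma2\big(\|U\|_F^2+\|V\|_F^2\big),\qquad U,V\in\mathbb R^{n\times r}.\tag{1}$$
Section II collects definitions and standard facts. Section III states the results, which hold for $2\le\gamma^2/n<4$.

- The landscape becomes benign at $m=r(2n+\gamma^2)$, which is exactly where $X^\star$ becomes a local minimum (Theorem 1).
- Above this threshold a robust strict saddle property holds (Theorem 2), and local search converges from every starting point in polynomial time (Corollary 2).
- For $\gamma^2=2n$ and $m$ between $4nr$ and $6nr$, the landscape is benign while nuclear norm minimization fails (Corollary 1).

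As in [1], we transfer information from matrix factorization to matrix sensing. At these sample sizes the two landscapes are not pointwise close, so we compare their *densities of critical points*. Appendix B treats the factorization of a multiple of $X^\star$ observed in Gaussian noise, where the critical points come from the singular value decomposition (SVD). Appendices C and D show that second-order critical points of the sensing problem are exponentially rarer than these. Appendices E and F deduce the main results.

### B. Relation to existing work

Most landscape theorems for matrix sensing use the restricted isometry property [1], [7]–[10]. The sharp condition of this type is $\delta_{2r}<1/2$ [10]. Nuclear norm minimization succeeds whenever $\delta_{2r}<1/\sqrt2$ [11], so these theorems cannot reach the regime studied here. McRae and Zhang [12] give sharp guarantees for factored least squares with a nuclear norm penalty. McRae [13] goes beyond restricted isometry, with sample sizes stated up to universal constants. To our knowledge, no earlier theorem locates the phase transition of a factored landscape for Gaussian sensing, or proves such a landscape benign below the convex threshold.

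There is prior evidence that nonconvex *algorithms* can beat that threshold. Tanner and Wei [14] observed this for iterative hard thresholding. Romanov and Gavish [15] reported near-optimal transitions for message passing with singular value shrinkage. Those findings concern particular trajectories, whereas our results cover every point of the landscape. The link between sensing and denoising thresholds is known for convex programs [5]. The unsquared residual in (1) comes from the square-root lasso [16], and the penalty is the factored nuclear norm of [17].

Our counting argument is a form of the Kac–Rice method, which has been applied to spin glasses [18], spiked tensors [19] and empirical risks [20]–[22]. We borrow three ideas from this literature: evaluating determinants through concentration of the spectrum [23], charging for the large deviation of an outlying eigenvalue [19], and extending a count to approximate critical points [24]. The new ingredient is the comparison with noisy factorization. It replaces a variational problem over $r\times r$ overlap matrices by a few scalar inequalities.

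### C. Notation

We write $\|\cdot\|$ for the Euclidean or spectral norm, and $\|\cdot\|_F$ and $\|\cdot\|_*$ for the Frobenius and nuclear norms. Singular values are $\sigma_1\ge\sigma_2\ge\cdots$, and $\mathcal H_k(X)$ is a best rank-$k$ approximation of $X$. The standard Gaussian density on $\mathbb R^{n\times n}$ is $\varphi$.

We let $\mathsf w(Z)$ be the quadratic Wasserstein distance from the empirical distribution of the singular values of $Z/\sqrt n$ to the quarter-circle law on $[0,2]$. If $\mathsf w(Z)\to0$, then $\|Z\|\ge(2-o(1))\sqrt n$.

Constants $c,C>0$ depend only on the parameters $\alpha,\lambda$ of Section III. "With high probability" means with probability at least $1-e^{-cnr}$ for all large $n$.

## II. Preliminaries

**Definition 1.** A critical point at which a function is twice differentiable is a *strict saddle* if the Hessian there has a negative eigenvalue. A pair $(U,V)$ is *balanced* if $U^{\mathrm T}U=V^{\mathrm T}V$.

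Let $\mathcal M$ be the manifold of $n\times n$ matrices of rank $r$, with the Frobenius metric. Its dimension is $d=r(2n-r)$. Let $X=PSQ^{\mathrm T}\in\mathcal M$ be a reduced SVD, with singular values $s_1\ge\dots\ge s_r$. The normal space at $X$ is $N_X=\{Z:P^{\mathrm T}Z=0,\ ZQ=0\}$, and the tangent space $T_X$ is its orthogonal complement. We write $\operatorname{grad}$ and $\operatorname{Hess}$ for Riemannian derivatives on $\mathcal M$.

We use the following standard facts.

**(F1)** Let $g$ be a standard Gaussian vector. If $f$ is 1-Lipschitz, then $\mathbb P(f(g)\ge\mathbb Ef(g)+u)\le e^{-u^2/2}$. If $\mathbb P(g\in\mathcal S)\ge1/2$, then $\mathbb P(\operatorname{dist}(g,\mathcal S)>u)\le e^{-u^2/2}$.

**(F2)** [25] $\mathbb P(\chi_d^2\le(1-u)d)\le e^{-du^2/4}$ for $u\ge0$.

**(F3)** [26] Let $\Gamma$ be $m\times d$ with independent $N(0,1/m)$ entries, where $m/d\to\alpha$. Let $B$ be deterministic and symmetric, with spectral distribution tending to $\mu$, and let $\vartheta\in[0,1)$. Then the spectral distribution of $\Gamma^{\mathrm T}\Gamma/(1-\vartheta)+B$ tends in probability to a law $\nu_\vartheta$. For nonreal $z$, the transform $g(z)=\int(x+z)^{-1}\nu_\vartheta(dx)$ satisfies
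$$g(z)=\int\frac{\mu(ds)}{s+u(z)},\qquad u(z)=z+\frac1{1-\vartheta+g(z)/\alpha}.\tag{2}$$

## III. Matrix Sensing with the Factorization Approach

### A. Assumptions and regularizer

**Assumption 1.** As $n\to\infty$, we have $r\ge1$, $r/n\to0$ and $m/(2nr)\to\alpha\in(0,\infty)$. The matrix $X^\star$ is deterministic, has rank $r$, and has condition number $\kappa\le e^n$.

**Assumption 2.** The weight is $\gamma=\lambda\sqrt n$ for a fixed $\lambda\in[\sqrt2,2)$.

The weight does not depend on $X^\star$. The regularizer balances the factors at critical points, and on balanced pairs $G(U,V)=F(UV^{\mathrm T})$, where
$$F(X)=\|\mathcal A(X)-y\|+\gamma\|X\|_*.$$
For $X$ with $\mathcal A(X)\ne y$, put
$$R=X^\star-X,\qquad\omega=\frac{\mathcal A(R)}{\|\mathcal A(R)\|},\qquad Z=\mathcal A^*(\omega).\tag{3}$$
Thus $-Z$ is the Euclidean gradient of the residual norm.

### B. Global geometry

**Theorem 1 (phase transition).** *Under Assumptions 1 and 2, the following hold with high probability.*

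1. *If $\alpha>1+\lambda^2/2$, then $G$ is smooth on $\{UV^{\mathrm T}\ne X^\star\}$, and every critical point in this set is a strict saddle. The local minima of $G$ are exactly the balanced factorizations of $X^\star$, and they are global minima.*
2. *If $\alpha<1+\lambda^2/2$, then no factorization of $X^\star$ is a local minimum of $G$.*

The first part follows from a quantitative statement.

**Theorem 2 (robust strict saddle property).** *Suppose Assumptions 1 and 2 hold and $\alpha>1+\lambda^2/2$. With high probability, every $X\ne X^\star$ of rank at most $r$ satisfies $\mathcal A(X)\ne y$ and $\|Z\|\ge(1+c)\gamma$. If $X$ has rank $r$, then in addition*
$$\|\operatorname{grad}F(X)\|_F\ge n^{-C}\qquad\text{or}\qquad\lambda_{\min}(\operatorname{Hess}F(X))\le-\frac{c\sqrt m}{\|X-X^\star\|_F}.$$

**Corollary 1.** *Suppose Assumption 1 holds with $2<\alpha<3$, and let $\gamma=\sqrt{2n}$. With high probability, every local minimum of $G$ satisfies $UV^{\mathrm T}=X^\star$, while $X^\star$ does not minimize the nuclear norm subject to $\mathcal A(X)=y$.*

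The proofs are in Appendices E and F.

*Remark 1.* The threshold $r(2n+\gamma^2)$ tends to the convex threshold $6nr$ as $\gamma$ tends to $2\sqrt n$, the norm of a Gaussian matrix. The convex program needs a weight this large to suppress additional singular values. The rank constraint does that without a penalty. Theorem 1 shows that lowering the weight to $\sqrt{2n}$ creates no spurious minima.

*Remark 2.* To leading order, $4nr$ is also the number of measurements at which a Gaussian map is known to be injective on all matrices of rank $r$ [27]. A single fixed matrix is identifiable from about $2nr$ measurements. We do not know whether a similar objective is benign between these two values, and we do not claim that the endpoint $\lambda=\sqrt2$ is optimal.

*Remark 3.* The results concern square matrices of known rank and the objective (1). They make no claim about the squared loss with the balancing regularizer used in [1]. The bound on $\kappa$ is needed only to absorb a factor $\log\kappa$ in the failure probability.

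### C. Application: local search

Given $X$ of rank at most $r$ with $\rho=\|\mathcal A(X)-y\|>0$, define the next iterate as follows, where $K$ is a sufficiently large constant.

- If $\sigma_r(X)<\rho n^{-4}$, move to $\mathcal H_{r-1}(X)+\rho n^{-3}ab^{\mathrm T}$, where $(a,b)$ is a leading singular pair of $Z$.
- Otherwise, move to the best of the points $\mathcal H_r(X\pm\rho n^{-K}\xi)$. Here $\xi$ is either the normalized gradient, if it is nonzero, or a unit eigenvector for the least eigenvalue of $\operatorname{Hess}F(X)$.

**Corollary 2.** *In the setting of Theorem 2, with high probability, the iterates from every $X_0$ of rank at most $r$ satisfy*
$$\|X_k-X^\star\|_F\le n^C(1-n^{-C})^k\|X_0-X^\star\|_F.$$

## Appendix A. Derivatives and typical events

For $X\in\mathcal M$ and any matrix $Z$, let $Z_N$ be the projection of $Z$ onto $N_X$, and put $Z^\circ=\gamma PQ^{\mathrm T}+Z_N$. Let $B$ be the Riemannian Hessian at $X$ of $\gamma\|\cdot\|_*-\langle Z^\circ,\cdot\rangle$. It depends only on $X$ and $Z_N$.

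**Lemma 1.** *With $Z$ as in (3), we have $\operatorname{grad}F(X)=Z^\circ-Z$ and*
$$\operatorname{Hess}F(X)[\xi,\xi]=\frac{\|(I-\omega\omega^{\mathrm T})\mathcal A(\xi)\|^2}{\|\mathcal A(R)\|}+B[\xi,\xi].\tag{4}$$
*The eigenvalues of $B$ are $(\gamma\pm\sigma_j(Z_N))/s_i$ for $i\le r$ and $j\le n-r$, together with $r^2$ numbers in $[0,\gamma/s_r]$.*

*Proof.* The nuclear norm is smooth on $\mathcal M$, with gradient $PQ^{\mathrm T}$. The Riemannian Hessian of a linear function depends only on its normal component. This gives the two formulas.

Since $X$ is critical for $\gamma\|\cdot\|_*-\langle Z^\circ,\cdot\rangle$, we may compute $B$ along any curve. Take
$$(P+\tau KS^{-1})(S+\tau E)(Q+\tau LS^{-1})^{\mathrm T},\qquad P^{\mathrm T}K=Q^{\mathrm T}L=0,$$
whose velocity is $\xi=PEQ^{\mathrm T}+KQ^{\mathrm T}+PL^{\mathrm T}$. Let $k_i,l_i$ be the columns of $K,L$. A second-order expansion gives
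$$B[\xi,\xi]=\sum_i\frac{\gamma\|k_i\|^2+\gamma\|l_i\|^2-2k_i^{\mathrm T}Z_Nl_i}{s_i}+\gamma\sum_{i<j}\frac{(E_{ij}-E_{ji})^2}{s_i+s_j},$$
from which the eigenvalues follow. ∎

Let $P_\star,Q_\star$ contain the singular vectors of $X^\star$, let $E_\star=P_\star Q_\star^{\mathrm T}$, and define
$$D_\star=\min\{\|\mathcal A(\xi)\|^2:\ \xi\in T_{X^\star},\ \langle E_\star,\xi\rangle=\sqrt r\}.\tag{5}$$
This is the squared distance from a standard Gaussian vector in $\mathbb R^m$ to the span of $d-1$ independent ones. It is therefore $\chi^2$ with $(m-d+1)_+$ degrees of freedom. With high probability, $D_\star/(nr)$ lies within any fixed distance of $2(\alpha-1)_+$.

From here through Appendix E we assume $\alpha>1+\lambda^2/2$. In particular, $\alpha>2$.

**Lemma 2.** *There are constants $c_1,C_1$ such that, for each fixed $\epsilon>0$, the following hold with high probability.*

*(a) $\|\mathcal A\|\le2n$, and $c_1\sqrt m\|\Delta\|_F\le\|\mathcal A(\Delta)\|\le C_1\sqrt m\|\Delta\|_F$ whenever $\operatorname{rank}\Delta\le2r$.*

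*(b) $\mathsf w(\mathcal A^*(\omega))\le\epsilon$ for every unit vector $\omega$.*

*(c) Every $X\in\mathcal M\setminus\{X^\star\}$ with $\|\operatorname{grad}F(X)\|_F\le1$ satisfies $\sigma_r(X^\star)/n\le\|R\|_F\le n\|X^\star\|_F$.*

*Proof.* (a) We have $\mathbb E\|\mathcal A\|\le n+\sqrt m$. By Chevet's inequality, the expected supremum of $\|\mathcal A(\Delta)\|$ over unit matrices of rank at most $4r$ is at most $\sqrt m+4\sqrt{nr}$. So (F1) gives both upper bounds, the second even for rank $4r$.

The unit matrices of rank at most $2r$ have an $h$-net of size at most $(9/h)^{(4n+2)r}$ [28, Lemma 3.1]. At each net point,
$$\mathbb P\big(\|\mathcal A(\Delta)\|\le2C_1h\sqrt m\big)\le(2\sqrt e\,C_1h)^m.$$
Since $\alpha>2$, the union bound is exponentially small for a small constant $h$. Take $c_1=C_1h$.

(b) For fixed $\omega$, the matrix $\mathcal A^*(\omega)$ is standard Gaussian. The function $\mathsf w$ is $(1/n)$-Lipschitz and its mean tends to zero, so it exceeds $\epsilon/2$ with probability at most $e^{-\epsilon^2n^2/32}$. An $(\epsilon/4)$-net of the sphere has $e^{O(m)}=e^{o(n^2)}$ points. A union bound and $\|\mathcal A\|\le2n$ finish the argument.

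(c) We have $\langle Z,X\rangle\ge\gamma\|X\|_*-\|X\|_F\ge0$. Hence
$$\|\mathcal A(R)\|=\langle Z,R\rangle\le\langle Z,X^\star\rangle\le\|\mathcal A(X^\star)\|,$$
and (a) gives the upper bound.

Suppose now that $\|R\|_F<\sigma_r(X^\star)/n$. The component of $X^\star$ in $N_X$ equals $(I-PP^{\mathrm T})R(X^\star)^\dagger R(I-QQ^{\mathrm T})$, which has norm at most $\|R\|_F/n$. In the same way, $R=\xi+\Delta$ with $\xi\in T_{X^\star}$, $\Delta\in N_{X^\star}$, $\operatorname{rank}\Delta\le r$ and $\|\Delta\|_F\le2\|R\|_F/n$. Also $\langle PQ^{\mathrm T},R\rangle\le\|X^\star\|_*-\|X\|_*\le\langle E_\star,R\rangle$. Expanding $\|\mathcal A(R)\|=\langle Z,R\rangle$ therefore yields
$$\|\mathcal A(\xi)\|-\gamma\langle E_\star,\xi\rangle\le(1+3C_1\sqrt m/n)\|R\|_F.$$
With high probability $D_\star\ge(1+c)^2r\gamma^2$, so $\gamma\langle E_\star,\xi\rangle\le\|\mathcal A(\xi)\|/(1+c)$. By (a), the left side is then at least a constant times $\sqrt m\|R\|_F$. This is a contradiction for large $n$. ∎

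**Lemma 3.** *Suppose Lemma 2(a) holds, $X\in\mathcal M$, $\|R\|_F=1$ and $\sigma_r(X)\ge n^{-4}$. Let $\psi(\xi)=\mathcal H_r(X+\xi)$ on the ball $\|\xi\|_F\le n^{-5}$ in $T_X$. Then the first three derivatives of $\psi$ and of $F\circ\psi$ are bounded by $n^C$. At $0$, the differential of $\psi$ is the identity, and $F\circ\psi$ has gradient $\operatorname{grad}F(X)$ and Hessian $\operatorname{Hess}F(X)$.*

*Proof.* The statements at $0$ hold because metric projection is a second-order retraction [29].

Put $\sigma=\sigma_r(X)$. Let $\phi$ be smooth and even, equal to $0$ on $[-1/3,1/3]$ and to $1$ outside $[-2/3,2/3]$. Apply the functions $x\phi(x/\sigma)$ and $|x|\phi(x/\sigma)$ to the symmetric dilation of $X+\xi$. The first result has off-diagonal block $\psi(\xi)$, and the second has trace $2\|\psi(\xi)\|_*$. The $k$-th derivative of a matrix function is a sum of $n^{O(k)}$ terms whose coefficients are $k$-th divided differences, and here these are $O(\sigma^{1-k})$. The residual term is controlled by Lemma 2(a). ∎

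## Appendix B. The geometry of noisy matrix factorization

Fix $t>0$ and let $Y=tX^\star+W$. A matrix $X\in\mathcal M$ is critical for $\frac1{2t}\|tX-Y\|_F^2+\gamma\|X\|_*$ exactly when, for some $Z_N\in N_X$,
$$Y=P(tS+\gamma I)Q^{\mathrm T}+Z_N,\qquad\text{equivalently}\qquad W=Z^\circ-tR.\tag{6}$$
The Hessian at this point is $tI+B$. We measure how atypical the noise $W$ is by
$$J_t(W)=\min\Big\{1,\ \max\Big\{1-\frac{\|W\|_F^2-\|Y-\mathcal H_r(Y)\|_F^2}d,\ \frac{\operatorname{dist}_F(W,\mathcal K)}{\sqrt{nr}}\Big\}\Big\},$$
where $\mathcal K=\{W:\|W\|\le2\sqrt n+2\}$.

Let $t_-=\sqrt m/(2n\|X^\star\|_F)$ and $t_+=4n\sqrt m/\sigma_r(X^\star)$. Our reference density is
$$q(X,Z_N)=\int_{t_-}^{t_+}\varphi(Z^\circ-tR)\,|\det(tI+B)|\,\exp\!\Big(\frac d4J_t(Z^\circ-tR)^2\Big)\frac{dt}t.$$

**Lemma 4.** $\int_{\mathcal M}\int_{N_X}q\,dZ_N\,dX\le e^{o(d)}$.

*Proof.* Fix $t$ and consider the map $(X,Z_N)\mapsto W=Z^\circ-tR$ on the normal bundle. Its differential is the identity on each fiber. By the Weingarten formula, the tangential part of its derivative along $\xi\in T_X$ is $(tI+B)\xi$. Its Jacobian is therefore $|\det(tI+B)|$.

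By (6), a preimage of $W$ is determined by a choice of $r$ singular triples of $Y$. So almost every $W$ has at most $\binom nr$ preimages. By the area formula, the integral over $(X,Z_N)$ at fixed $t$ is at most $\binom nr\mathbb E\,e^{dJ_t(W)^2/4}$, with $W$ standard Gaussian.

Let $Q_\perp$ complete $Q_\star$ to an orthogonal matrix, and let $O$ be an orthonormal basis of the range of $YQ_\star$. Then
$$\|Y-\mathcal H_r(Y)\|_F\le\|(I-OO^{\mathrm T})Y\|_F=\|(I-OO^{\mathrm T})WQ_\perp\|_F.$$
Hence
$$\|W\|_F^2-\|Y-\mathcal H_r(Y)\|_F^2\ge\|WQ_\star\|_F^2+\|O^{\mathrm T}WQ_\perp\|_F^2.$$
The right side is $\chi^2_d$, because $O$ depends only on $WQ_\star$. Also $\mathbb P(W\in\mathcal K)\ge1/2$ and $d\le2nr$. So (F1) and (F2) give $\mathbb P(J_t>u)\le2e^{-du^2/4}$. As $J_t\le1$, it follows that $\mathbb E\,e^{dJ_t^2/4}\le1+d/2$.

Finally, $\binom nr\le n^r=e^{o(d)}$ and $\log(t_+/t_-)\le\log(8n^3\kappa)=e^{o(d)}$. ∎

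A critical point in (6) need not use the $r$ largest singular values of $Y$. The next lemma bounds the resulting loss in terms of the negative curvature.

**Lemma 5.** *Let $W=Z^\circ-tR$. Suppose $J=J_t(W)<1$ and $B\succeq-(1+\varrho)tI$ for some $\varrho\ge0$. Put $\bar y=2+2/\sqrt n+J$ and $a=\varrho(\bar y-\lambda)$. Then*
$$\|W\|_F^2-\|Z_N\|_F^2\ge(1-J)d-nr\,a(2\bar y+a).$$

*Proof.* The singular values of $Y/\sqrt n$ are the *selected* values $y_i=\lambda+ts_i/\sqrt n$ and the values $z_j=\sigma_j(Z_N)/\sqrt n$ for $j\le n-r$. By Lemma 1, the hypothesis on $B$ gives $z_j\le y_i+\varrho(y_i-\lambda)$ for all $i,j$.

Let $y_{(1)}\ge\dots\ge y_{(k)}$ be the selected values that are not among the $r$ largest. Exactly $k$ of the $z_j$ take their places, so
$$\|Z_N\|_F^2-\|Y-\mathcal H_r(Y)\|_F^2\le n\sum_{l\le k}\big[2\varrho\,y_{(l)}(y_{(l)}-\lambda)+\varrho^2(y_{(l)}-\lambda)^2\big].$$
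Weyl's inequality gives $\sqrt n\,y_{(l)}\le\sigma_{r+l}(Y)\le\sigma_l(W)$. Thus $y_{(l)}\le2+2/\sqrt n+h_l$, where $\sum_lh_l^2\le rJ^2$. By the Minkowski and Cauchy–Schwarz inequalities, the sum above is at most $ra(2\bar y+a)$. The definition of $J$ also gives $\|W\|_F^2-\|Y-\mathcal H_r(Y)\|_F^2\ge(1-J)d$. ∎

## Appendix C. The determinant of a nearly positive Hessian

**Lemma 6.** *Let $d\to\infty$, $m/d\to\alpha>1$ and $\epsilon\downarrow0$. Let $\bar B$ be deterministic symmetric $d\times d$ matrices of bounded norm, with spectral distribution tending to $\mu$ and $-\lambda_{\min}(\bar B)\to b$. Assume that $\Lambda(u)=\int\log|u+s|\,\mu(ds)$ is $C^1$ on $(0,\infty)$ and that $u\Lambda'(u)\le1$. Put*
$$\Psi(u)=\Lambda(u)+\alpha(u-1-\log u).$$
*Let $\Gamma$ have $m-1$ independent rows with law $N(0,(I-vv^{\mathrm T})/m)$, where $\|v\|\le1$, and let $H=\Gamma^{\mathrm T}\Gamma+\bar B$. Suppose that*
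$$\tfrac1d\log\mathbb E\big[\det(H+2\epsilon I)\mathbf 1\{H\succeq-\epsilon I\}\big]\to\ell>-\infty.$$
*Then there is $\iota>0$ such that $\Psi'(\iota)=0$, $\Psi'\ge0$ on $[\iota,\infty)$, and $\ell\le\Psi(\iota)$. If $b>\iota$, then for every $\vartheta\in(0,1)$,*
$$\ell\le\Psi(\iota)-\tfrac12\inf_{u\ge\iota}\big\{\Psi(u)-\Psi(\iota)+\alpha\vartheta(b-u)\big\}.\tag{7}$$

*Proof.* **Reduction to typical spectra.** Let $\xi$ be a unit eigenvector for $\lambda_{\min}(\bar B)$. Choose a subspace of dimension $d-2$ orthogonal to $\xi$ and $v$. Let $\Gamma'$ be the restriction of $\Gamma$ to this subspace, and $B'$ the compression of $\bar B$. Then $\Gamma'$ has independent $N(0,1/m)$ entries and is independent of $\Gamma\xi$. Put $H_\vartheta=\Gamma'^{\mathrm T}\Gamma'/(1-\vartheta)+B'$.

We have $\mathbb P(\|\Gamma\|>2+u)\le e^{-mu^2/2}$, and the determinant is at most $(\|\Gamma\|^2+O(1))^d$. So restricting to $\|\Gamma\|\le L$, for a large constant $L$, does not change $\ell$.

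On $\{\|\Gamma'\|\le L\}$, the statistic $d^{-1}\operatorname{tr}f(H_\vartheta)$ is $O(d^{-1/2})$-Lipschitz in $\Gamma'$ for every Lipschitz $f$. By (F1), a deviation of fixed size has probability $e^{-\Omega(d^2)}$ and can be discarded. We may therefore assume that the spectral distributions of $H_0$ and $H_\vartheta$ converge to the laws $\nu_0$ and $\nu_\vartheta$ of (F3). The event $H\succeq-\epsilon I$ implies $H_\vartheta\succeq H_0\succeq-\epsilon I$. Since $\ell>-\infty$, both laws are supported on $[0,\infty)$.

**Logarithmic potentials.** The functions $g$ and $u$ of (2) are now analytic near $(0,\infty)$ and real on it, with $u'\ge1$. By (2), the transform of $\mu$ continues analytically, with real values, across the interval $u((0,\infty))$. Hence $\mu$ has no mass on the reflected interval, and $g(z)=\Lambda'(u(z))$ for $z>0$. With $w=u(z)-z$, we obtain
$$L_\vartheta(z):=\int\log(x+z)\,\nu_\vartheta(dx)=\Lambda(u)+\alpha\big[(1-\vartheta)w-1-\log((1-\vartheta)w)\big].$$
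Indeed, both sides have derivative $g(z)$ and equal $\log z+o(1)$ at infinity.

Since $wg\le u\Lambda'(u)\le1$, we have $(1-\vartheta)w=1-wg/\alpha\ge1-1/\alpha$. So $\iota_\vartheta=u(0+)$ is positive, and
$$L_\vartheta(0+)=\Psi(\iota_\vartheta)-\alpha\vartheta\iota_\vartheta-\alpha\log(1-\vartheta).\tag{8}$$
Set $\iota=\iota_0$. Because $H_\vartheta\succeq H_0$, the transform $g$ for $\vartheta$ is at most the one for $0$, and so $\iota_\vartheta\ge\iota$. For $\vartheta=0$ we have $\Psi'(u(z))=\alpha(1/w-1/u)$. This is nonnegative and tends to zero as $z\downarrow0$, which proves the statements about $\Psi'$.

Fix $z>0$. On the restricted event, Fischer's inequality gives
$$\det(H+2\epsilon I)\le O(1)\det(H_0+zI)=e^{dL_0(z)+o(d)}.$$
Letting $z\downarrow0$ proves $\ell\le\Psi(\iota)$.

**The outlier.** Let $0<z<b$ and $M=I-\Gamma'(H_0+zI)^{-1}\Gamma'^{\mathrm T}$, so that $M\preceq I$. Write $\Gamma\xi=\sqrt{1-\langle v,\xi\rangle^2}\,h$, where $h\sim N(0,I/m)$ is independent of $\Gamma'$. By taking a Schur complement, $H+zI\succeq0$ implies $h^{\mathrm T}Mh\ge b-z-o(1)$. Given $\Gamma'$, Markov's inequality bounds the probability of this event by
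$$e^{-m\vartheta(b-z-o(1))/2}\det(I-\vartheta M)^{-1/2}.$$
Sylvester's determinant identity gives
$$\det(I-\vartheta M)=(1-\vartheta)^{m-1}\frac{\det(H_\vartheta+zI)}{\det(H_0+zI)}.$$
Consequently,
$$\ell\le L_0(z)-\tfrac12\big[\alpha\vartheta(b-z)+\alpha\log(1-\vartheta)+L_\vartheta(z)-L_0(z)\big].$$
Let $z\downarrow0$, and use (8) and $\iota_\vartheta\ge\iota$. ∎

## Appendix D. Comparison of the two densities

Fix $X\in\mathcal M\setminus\{X^\star\}$ and put
$$t_X=\frac{\sqrt m}{\|R\|_F},\qquad\zeta=\frac{\langle Z,R\rangle}{\sqrt m\|R\|_F}.$$
The vector $\mathcal A(R)$ is independent of the restriction of $\mathcal A$ to $R^\perp$. Split this restriction into its row along $\omega$ and the remaining $m-1$ rows.

The first row is the component of $Z$ in $R^\perp$. The component of $Z$ along $R$ is $\zeta\sqrt m=\|\mathcal A(R)\|/\|R\|_F$, which has law $\chi_m$. Thus $Z$ has density $k_m\zeta_+^{m-1}\varphi(Z)$, where $k_m=e^{m/2+O(\log m)}$ by Stirling's formula.

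The remaining rows are independent of $Z$, and they give the first term of (4). Hence
$$\operatorname{Hess}F(X)=\frac{t_X}\zeta H,\qquad H=\Gamma^{\mathrm T}\Gamma+\bar B,\qquad\bar B=\frac\zeta{t_X}B.\tag{9}$$
Here $\Gamma$ is as in Lemma 6, with $v$ the projection of $R/\|R\|_F$ onto $T_X$. Define
$$p_\epsilon(X,Z)=k_m\zeta^{m-1}\varphi(Z)\Big(\frac{t_X}\zeta\Big)^d\,\mathbb E_\Gamma\big[\det(H+2\epsilon I)\mathbf 1\{H\succeq-\epsilon I\}\big].$$
Call $(X,Z)$ *$\epsilon$-admissible* if
$$\frac{\sigma_r(X^\star)}{2n}\le\|R\|_F\le2n\|X^\star\|_F,\qquad c_1\le\zeta\le C_1,\qquad\mathsf w(Z)\le\epsilon,\qquad\|Z-Z^\circ\|_F\le1.$$

**Proposition 1.** *There is $\epsilon>0$, depending only on $\alpha$ and $\lambda$, with the following property. If $n\ge1/\epsilon$, $r\le\epsilon n$ and $|m/(2nr)-\alpha|\le\epsilon$, then every $\epsilon$-admissible pair satisfies*
$$p_\epsilon(X,Z)\le e^{-\epsilon d}q(X,Z_N).$$

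*Proof.* Suppose not. Then there is a sequence of instances with $\epsilon\to0$ and $\liminf d^{-1}\log(p_\epsilon/q)\ge0$. We pass to subsequences freely, and we also write $\zeta$ for the limit of $\zeta$. Let $\ell_n$ be $d^{-1}$ times the logarithm of the expectation in $p_\epsilon$.

**Step 1: the basic inequality.** Let $t=\theta t_X$ with $1\le\theta\le2$. Then $t\in[t_-,t_+]$, and
$$\frac{\varphi(Z^\circ-tR)}{\varphi(Z)}=e^{m(\theta\zeta-\theta^2/2)+o(d)},\qquad tI+B=\frac{t_X}\zeta(\theta\zeta I+\bar B).$$
Fix $h\in(0,1]$, restrict the integral defining $q$ to $\theta\in[1,1+h]$, and apply Jensen's inequality. This gives
$$\frac1h\int_1^{1+h}\Big[\alpha\Big(\theta\zeta-\frac{\theta^2}2\Big)+\frac1d\log|\det(\theta\zeta I+\bar B)|+\frac{J_t^2}4\Big]d\theta\le\ell_n+\alpha\Big(\log\zeta+\frac12\Big)+o(1),\tag{10}$$
where $J_t=J_t(Z^\circ-tR)$. For $h=1$ the left side is bounded below, uniformly in $\bar B$. So $\ell_n$ is bounded below.

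Put $\beta_i=\zeta\sqrt n/(t_Xs_i)$ and $z_j=\sigma_j(Z_N)/\sqrt n$. Apart from $r^2=o(d)$ eigenvalues in $[0,\lambda\beta_r]$, the spectrum of $\bar B$ consists of the numbers $\beta_i(\lambda\pm z_j)$. The matrix $Z-Z_N$ has rank at most $2r$, so the empirical distribution of the $\pm z_j$ tends to the semicircle law on $[-2,2]$.

In particular, $z_1\ge2-o(1)$. Since $\lambda<2$, we get $\|\bar B\|\le Cb_n$, where $b_n=-\lambda_{\min}(\bar B)=\beta_r(z_1-\lambda)$. The event $H\succeq-\epsilon I$ forces $\|\Gamma\|^2\ge b_n-\epsilon$, so
$$e^{d\ell_n}\le\mathbb E\big[(C\|\Gamma\|^2+C)^d\,\mathbf 1\{\|\Gamma\|^2\ge b_n-\epsilon\}\big].$$
Thus $\ell_n$ is bounded above, and $b_n\to\infty$ would force $\ell_n\to-\infty$. It follows that $b_n$, $\|\bar B\|$ and the $\beta_i$ are bounded.

We may now assume that $\ell_n\to\ell$, that $b_n\to b$, and that the empirical distribution of the $\beta_i$ tends to a law $\pi$. The spectral distribution of $\bar B$ then tends to the law $\mu$ of $\beta(\lambda-s)$, where $\beta\sim\pi$ and $s$ is an independent semicircular variable. Define $\Lambda$ and $\Psi$ as in Lemma 6. Step 2 shows that they are $C^1$.

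The average of $\log|\theta\zeta+s|$ over $\theta\in[1,1+h]$ is continuous in $(\zeta,s)$. We can therefore let $n\to\infty$ in (10), and then let $h\downarrow0$. A diagonal argument gives scales $t=(1+o(1))t_X$ along which $J_t\to J$, with
$$J^2/4\le\ell-\Psi(\zeta).\tag{11}$$

**Step 2: the shape of $\Psi$.** The logarithmic potential of the semicircle law has derivative $y/2$ at $y\in[0,2]$. At $y=w+1/w$ with $0<w\le1$, its derivative is $w$. Hence
$$u\Lambda'(u)=1-\bar f(u),\qquad\bar f(u)=\int f(\lambda+u/\beta)\,\pi(d\beta),$$
where $f(\infty)=0$ and
$$f(y)=\begin{cases}1-y(y-\lambda)/2,&\lambda\le y\le2,\\ \lambda w-w^2,&y=w+1/w,\ 0<w\le1.\end{cases}$$

The function $f$ is continuous, with values in $[0,1]$. On $[\lambda,2]$ it decreases to $\lambda-1$. On $[2,\infty]$ it is concave in $w$ and at most $\lambda^2/4$. For $\lambda\in[\sqrt2,2)$ we have $4(\lambda-1)/\lambda^2\ge2(\sqrt2-1)>0.82$. Therefore $f(y')\ge0.82f(y)$ whenever $y'\le y$, and so
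$$\bar f(u')\ge0.82\,\bar f(u)\qquad\text{for }u'\le u.\tag{12}$$

Put $u_0=1-1/\alpha$, so that $\alpha u_0>1$. Then
$$\Psi'(u)=\frac{\alpha(u-u_0)-\bar f(u)}u.$$
Lemma 6 applies and provides $\iota$. Define
$$\delta=\sup_{u\ge\iota}\bar f(u)\in[0,1],\qquad u_1=u_0+0.82\,\delta/\alpha,\qquad u_2=u_0+\delta/\alpha.$$
By (12) and the definition of $\delta$,
$$\Psi'(u)\le\frac{\alpha(u-u_1)}u\le\frac{\alpha(u-u_1)}{u_1}\quad(u\le\iota),\qquad\Psi'(u)\ge\frac{\alpha(u-u_2)}u\quad(u\ge\iota).\tag{13}$$
Since $\Psi'(\iota)=0$, we have $u_1\le\iota\le u_2$.

**Step 3: bounds on $\zeta$, $J$ and $b$.** Suppose $b>u_2$, and apply (7) with $\vartheta=1-u_2/b$. For $\iota\le u\le u_2$, the expression in braces is at least $\alpha(b-u_2)^2/b$. For $u\ge u_2$, by (13) it is at least
$$\alpha\big[u-u_2-u_2\log(u/u_2)+\vartheta(b-u)\big].$$
This function is smallest at $u=b$, where it is at least $\alpha(b-u_2)^2/(2b)$. Combining with (11), we obtain in all cases
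$$\frac{J^2}4+\frac{\alpha(b-u_2)_+^2}{4b}\le\Psi(\iota)-\Psi(\zeta),\tag{14}$$
where the second term is read as zero if $b\le u_2$.

If $\zeta\ge\iota$, the right side of (14) is at most zero. If $\zeta<\iota$, then by (13) it is at most
$$\frac\alpha{2u_1}\big[(u_2-u_1)^2-(\zeta-u_1)^2\big].$$
The left side of (14) is nonnegative. So in both cases $\zeta\ge2u_1-u_2$, that is,
$$\alpha(\zeta-u_0)\ge0.64\,\delta.\tag{15}$$
In both cases, too, the right side of (14) is at most $0.0162\,\delta^2/(\alpha u_1)$. As $\alpha u_1>1$, this gives
$$J\le0.26\,\delta.\tag{16}$$

Next put $x=\alpha(b-u_2)_+$. Then $b/u_1\le1.18+x$, so (14) gives
$$x^2\le0.0648\,\delta^2(1.18+x).$$
Using $\delta\le1$, we first get $x\le0.32$, and then $x\le0.32\,\delta$. With (15), it follows that $\alpha(b-\zeta)\le0.68\,\delta$ and $\alpha\zeta\ge1+0.64\,\delta$. Hence
$$\varrho:=\Big(\frac b\zeta-1\Big)_+\le\frac{0.68\,\delta}{1+0.64\,\delta}.$$
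Also $2-\lambda+J\le0.59(1+0.64\,\delta)$. So $a:=\varrho(2-\lambda+J)$ is at most $0.402\,\delta$, and
$$a(2+J+a/2)\le0.402\cdot2.461\,\delta\le\delta.\tag{17}$$

**Step 4: contradiction.** Take $W=Z^\circ-tR$ at the scales chosen in Step 1. Then
$$\frac{\|W\|_F^2-\|Z_N\|_F^2}d=\frac{r\gamma^2-2t\langle Z^\circ,R\rangle+t^2\|R\|_F^2}d\ \longrightarrow\ \frac{\lambda^2}2+\alpha(1-2\zeta).$$
We have $-\lambda_{\min}(B)/t\to b/\zeta$, and $J<1$ by (16). Lemma 5 therefore shows that this limit is at least $1-J-a(2+J+a/2)$. Rearranging,
$$2\alpha(\zeta-u_0)\le-\Big(\alpha-1-\frac{\lambda^2}2\Big)+J+a(2+J+a/2).$$
By (15)–(17), this implies
$$1.28\,\delta\le-(\alpha-1-\lambda^2/2)+1.26\,\delta,$$
which contradicts $\alpha>1+\lambda^2/2$. ∎

## Appendix E. Proof of Theorem 2 (robust strict saddle property)

Take $\epsilon$ from Proposition 1. Work on the event of Lemma 2, with tolerance at most $\epsilon$ and small enough that (b) implies $\|Z\|\ge(1+c)\gamma$. This is possible because $\lambda<2$. Together with Lemma 2(a), it proves the first assertion.

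**An upper bound on a weighted volume.** Let $\tau=n^{-K_0}$ for a large constant $K_0$, and let $v_\tau$ be the volume of a ball of radius $\tau$ in $\mathbb R^d$. Let $\mathcal S$ be the random set of $X\in\mathcal M$ such that $(X,Z)$ is $\epsilon$-admissible, $\|\operatorname{grad}F(X)\|_F\le\tau$, and $H\succeq-\epsilon I$. Define
$$\mathcal I=\int_{\mathcal S}(t_X/\zeta)^d\det(H+2\epsilon I)\,dX.$$
The gradient condition confines the tangential part of $Z$ to a ball of radius $\tau$. By Fubini's theorem, Proposition 1 and Lemma 4,
$$\mathbb E\,\mathcal I\le v_\tau e^{-\epsilon d}\iint q\le v_\tau e^{-\epsilon d+o(d)}.$$
So, with high probability,
$$\mathcal I\le v_\tau e^{-\epsilon d/2}.\tag{18}$$

**A single bad point violates (18).** Suppose $X_0\in\mathcal M\setminus\{X^\star\}$ has $\|\operatorname{grad}F(X_0)\|_F\le\tau/n$ and $H(X_0)\succeq-\epsilon I/2$. Scaling $X$ and $X^\star$ by a common factor leaves $Z$, $H$, the gradient and $\mathcal I$ unchanged. We may therefore assume $\|X_0-X^\star\|_F=1$.

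Since $\|Z-Z^\circ\|\le1$, we have $\|Z_N\|-\gamma\ge c\sqrt n$. By Lemma 1, Lemma 2(a) and the lower bound on $H(X_0)$,
$$\frac{\|Z_N\|-\gamma}{\sigma_r(X_0)}\le C\sqrt m.$$
Hence $\sigma_r(X_0)\ge1/n$, and Lemma 3 applies at $X_0$.

Let $L=(t_X/\zeta)(H+2\epsilon I)$, evaluated at $X_0$. For large $n$ we have $L\succeq I$. Moreover, $\|\operatorname{Hess}F(X_0)\xi\|_F\le\|L\xi\|_F$ for all $\xi$. Consider the ellipsoid
$$\mathcal E=\{\xi\in T_{X_0}:\|L\xi\|_F\le(1-2/n)\tau\}.$$
For $K_0$ large enough, Lemma 3 gives the following, uniformly on $\mathcal E$.

- The map $\psi$ is injective, and its differential changes lengths by a factor $1+o(1)$.
- The gradient at $\psi(\xi)$ has norm at most $\tau/n+(1-2/n)\tau+n^C\tau^2\le\tau$.
- The matrix $H$ changes by $o(1)$ in norm, while $t_X/\zeta$ and $\|R\|_F$ change by factors $1+o(1)$.

Together with Lemma 2, whose part (c) we apply at $X_0$, these facts show that $\psi(\mathcal E)\subset\mathcal S$. Therefore
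$$\mathcal I\ge e^{-o(d)}\det(L)\operatorname{vol}(\mathcal E)=e^{-o(d)}v_\tau,$$
which contradicts (18).

So every $X\in\mathcal M\setminus\{X^\star\}$ has $\|\operatorname{grad}F(X)\|_F>\tau/n$ or $\lambda_{\min}(H)<-\epsilon/2$. The theorem now follows from (9) and $\zeta\le C_1$. ∎

## Appendix F. Proofs of Theorem 1 and the corollaries

### A. Proof of Theorem 1

Near a balanced factorization of a matrix in $\mathcal M$, every nearby matrix in $\mathcal M$ has balanced factors that depend smoothly on it. Along this section, $G=F$.

*Part 1.* By Theorem 2, $G$ is smooth wherever $X=UV^{\mathrm T}\ne X^\star$. At a critical point in this set, $ZV=\gamma U$ and $Z^{\mathrm T}U=\gamma V$. Hence $\gamma U^{\mathrm T}U=U^{\mathrm T}ZV=\gamma V^{\mathrm T}V$, and the pair is balanced.

If $X$ has rank $r$, the smooth section shows that $\operatorname{grad}F(X)=0$. Theorem 2 then gives a direction of negative curvature for $F$, and hence for $G$.

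If $X$ has smaller rank, there is a unit vector $e$ with $Ue=Ve=0$. Let $(a,b)$ be a leading singular pair of $Z$. Then
$$G(U+\tau ae^{\mathrm T},V+\tau be^{\mathrm T})=G(U,V)-\tau^2(\|Z\|-\gamma)+O(\tau^4),$$
so the point is again a strict saddle.

Every local minimum therefore factors $X^\star$. Differentiating along $(U\exp(\tau E),V\exp(-\tau E))$ for symmetric $E$ shows that it is balanced. Since $G$ is coercive, a global minimum exists. All balanced factorizations of $X^\star$ have the same value $\gamma\|X^\star\|_*$, so all of them are global minima.

*Part 2.* The same differentiation rules out unbalanced factorizations of $X^\star$. With high probability $D_\star<r\gamma^2$. Let $\xi$ attain the minimum in (5). Along a curve in $\mathcal M$ leaving $X^\star$ with velocity $-\xi$, the one-sided derivative of $F$ is $\sqrt{D_\star}-\gamma\sqrt r<0$. Lifting this curve through the smooth section rules out the balanced factorizations. ∎

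### B. Proof of Corollary 1

The first claim is Theorem 1 with $\lambda=\sqrt2$. The second is the known convex threshold [4], [5], for which we include a short proof.

If $X^\star$ minimizes the nuclear norm, there is $p\in\mathbb R^m$ such that $\|\mathcal A^*(p)\|\le1$ and the projection of $\mathcal A^*(p)$ onto $T_{X^\star}$ is $E_\star$. For each fixed $h>0$, Lemma 2(b) gives $\|p\|^2\le(1+h)/(4n)$. For the minimizer $\xi$ in (5),
$$r=\langle p,\mathcal A(\xi)\rangle^2\le\frac{(1+h)D_\star}{4n}.$$
With high probability this fails for small $h$, because $D_\star/(nr)$ concentrates at $2(\alpha-1)<4$. ∎

### C. Proof of Corollary 2

Consider a step of the first kind, and let $\Delta$ be the change in $X$. The residual norm after the step is at most $\rho-\langle Z,\Delta\rangle+\|\mathcal A(\Delta)\|^2/(2\rho)$. By Theorem 2 and Lemma 2(a), $F$ decreases by at least
$$\rho\big(c\gamma n^{-3}-C\sqrt m\,n^{-4}-Cmn^{-6}\big)\ge\rho n^{-3}.$$

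For a step of the second kind, scale so that $\|R\|_F=1$. Then $\rho\ge1$ and Lemma 3 applies. Theorem 2 and Taylor's formula show that, for $K$ large, one of the candidates decreases $F$ by at least $\rho n^{-C}$.

By Theorem 1, $X^\star$ minimizes $F$ among matrices of rank at most $r$. By Lemma 2(a),
$$F(X)-F(X^\star)\le\rho+\gamma\sqrt{2r}\,\|R\|_F\le C\rho.$$
Thus each step multiplies the gap $F(X)-F(X^\star)$ by at most $1-n^{-C}$, and the gap lies between $\rho n^{-C}$ and $C\rho$. Since $\rho$ is comparable to $\sqrt m\|R\|_F$, the claim follows. ∎

## References

[1] Z. Zhu, Q. Li, G. Tang, and M. B. Wakin, "The global optimization geometry of low-rank matrix optimization," arXiv:1703.01256.

[2] B. Recht, M. Fazel, and P. A. Parrilo, "Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization," *SIAM Review*, 2010.

[3] V. Chandrasekaran, B. Recht, P. A. Parrilo, and A. S. Willsky, "The convex geometry of linear inverse problems," *Found. Comput. Math.*, 2012.

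[4] D. Amelunxen, M. Lotz, M. B. McCoy, and J. A. Tropp, "Living on the edge: Phase transitions in convex programs with random data," *Inf. Inference*, 2014.

[5] D. L. Donoho, M. Gavish, and A. Montanari, "The phase transition of matrix recovery from Gaussian measurements matches the minimax MSE of matrix denoising," *PNAS*, 2013.

[6] S. Burer and R. D. C. Monteiro, "A nonlinear programming algorithm for solving semidefinite programs via low-rank factorization," *Math. Program.*, 2003.

[7] S. Bhojanapalli, B. Neyshabur, and N. Srebro, "Global optimality of local search for low rank matrix recovery," *NeurIPS*, 2016.

[8] D. Park, A. Kyrillidis, C. Caramanis, and S. Sanghavi, "Non-square matrix sensing without spurious local minima via the Burer–Monteiro approach," *AISTATS*, 2017.

[9] R. Ge, C. Jin, and Y. Zheng, "No spurious local minima in nonconvex low rank problems: A unified geometric analysis," *ICML*, 2017.

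[10] R. Y. Zhang, "Sharp global guarantees for nonconvex low-rank recovery in the noisy overparameterized regime," arXiv:2104.10790.

[11] T. T. Cai and A. Zhang, "Sparse representation of a polytope and recovery of sparse signals and low-rank matrices," *IEEE Trans. Inf. Theory*, 2014.

[12] A. D. McRae and R. Y. Zhang, "Sharp recovery and landscape guarantees for the nonconvex matrix LASSO," arXiv:2604.19381.

[13] A. D. McRae, "Low-rank matrix recovery landscapes beyond RIP with application to rank-one measurements," arXiv:2609.06146.

[14] J. Tanner and K. Wei, "Normalized iterative hard thresholding for matrix completion," *SIAM J. Sci. Comput.*, 2013.

[15] E. Romanov and M. Gavish, "Near-optimal matrix recovery from random linear measurements," *PNAS*, 2018.

[16] A. Belloni, V. Chernozhukov, and L. Wang, "Square-root lasso: Pivotal recovery of sparse signals via conic programming," *Biometrika*, 2011.

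[17] N. Srebro, J. Rennie, and T. Jaakkola, "Maximum-margin matrix factorization," *NeurIPS*, 2004.

[18] A. Auffinger, G. Ben Arous, and J. Černý, "Random matrices and complexity of spin glasses," *Comm. Pure Appl. Math.*, 2013.

[19] G. Ben Arous, S. Mei, A. Montanari, and M. Nica, "The landscape of the spiked tensor model," *Comm. Pure Appl. Math.*, 2019.

[20] A. Maillard, G. Ben Arous, and G. Biroli, "Landscape complexity for the empirical risk of generalized linear models," *MSML*, 2020.

[21] K. Asgari, A. Montanari, and B. Saeed, "Local minima of the empirical risk in high dimension: General theorems and convex examples," preprint, 2025.

[22] A. Maillard, T. Bonnaire, and G. Biroli, "Topological exploration of high-dimensional empirical risk landscapes: General approach, and applications to phase retrieval," arXiv:2602.17779.

[23] G. Ben Arous, P. Bourgade, and B. McKenna, "Exponential growth of random determinants beyond invariance," *Probab. Math. Phys.*, 2022.

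[24] B. Huang and M. Sellke, "Strong topological trivialization of multi-species spherical spin glasses," preprint, 2023.

[25] B. Laurent and P. Massart, "Adaptive estimation of a quadratic functional by model selection," *Ann. Statist.*, 2000.

[26] V. A. Marchenko and L. A. Pastur, "Distribution of eigenvalues for some sets of random matrices," *Mat. Sb.*, 1967.

[27] Y. C. Eldar, D. Needell, and Y. Plan, "Uniqueness conditions for low-rank matrix recovery," *Appl. Comput. Harmon. Anal.*, 2012.

[28] E. J. Candès and Y. Plan, "Tight oracle inequalities for low-rank matrix recovery from a minimal number of noisy random measurements," *IEEE Trans. Inf. Theory*, 2011.

[29] P.-A. Absil and J. Malick, "Projection-like retractions on matrix manifolds," *SIAM J. Optim.*, 2012.
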